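# On the intersection of laminar currents with arbitrary potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the wedge product of two diffuse strongly approximable laminar currents whenever it is defined. It is the geometric intersection measure, plus Dirac masses given by Noether's formula at the points where both Lelong numbers are positive.

On a projective surface the same formula gives the cohomological intersection number, even when the wedge product is not defined. It follows that $\mathbb P^2$ carries no diffuse uniformly laminar closed current, and that every birational map of a rational surface with dynamical degree $\lambda_1>1$ has a mixing measure of entropy $\log\lambda_1$.

## 1. Introduction

Bedford, Lyubich and Smillie [BLS] introduced laminar currents to describe the equilibrium measure of a Hénon map by intersections of stable and unstable discs. Dujardin [Du2] made this description independent of dynamics. He singled out the *strongly approximable* currents, which are limits of curves of controlled topology, and proved that two of them intersect geometrically if their potentials are continuous. This hypothesis was weakened in [Du4, DDG]. The sharpest version, recorded in [Du5, §1.3], requires that the product give no mass to pluripolar sets.

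We show that no hypothesis on the potentials is needed, and we compute the non-geometric part of the product exactly. As in [Du2], our currents are *diffuse*, that is, they do not charge curves. Let $T_1\dot\wedge T_2$ be the measure obtained by intersecting the discs of $T_1$ and $T_2$, let $[p]$ be the Dirac mass at $p$, and put
$$I_p(T_1,T_2)=\sum_{p'}\nu(T_1,p')\,\nu(T_2,p').$$
Here $p'$ runs over $p$ and its infinitely near points, and $\nu$ is the Lelong number of the strict transform.

**Theorem.** *Let $T_1,T_2$ be diffuse strongly approximable currents on a complex surface $X$.*

*i. If $T_1\wedge T_2$ is admissible, then*
$$T_1\wedge T_2=T_1\dot\wedge T_2+\sum_p I_p(T_1,T_2)\,[p].$$
*So the product is geometric if and only if there is no point where both Lelong numbers are positive.*

*ii. If $X$ is projective then, whether or not the product is admissible,*
$$\{T_1\}\cdot\{T_2\}=\mathbf M(T_1\dot\wedge T_2)+\sum_p I_p(T_1,T_2).$$

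The theorem holds in a larger class, which contains the diffuse uniformly laminar currents. Hence such a current has zero self-intersection on any projective surface, and none exists on $\mathbb P^2$. The latter question is listed as open in [Du5, §1.5]. The answer was known for transversally Lipschitz laminations [FS, Ka].

The second application concerns birational maps. Dujardin [Du4] constructed a measure of maximal entropy assuming that the Green currents satisfy $T^+\dot\wedge T^-\neq0$, and asked for a geometric proof of this property. It was known under the energy conditions of [BD] and [DDG], and in particular over number fields [JR]. Such a condition still underlies the existence statement used in the recent paper [LZ]. We prove that $T^+\dot\wedge T^-$ never vanishes.

The proof regularizes $T_1$ by Kiselman's attenuation of singularities [Ki]. This amounts to discarding, on each vertical line, a fixed mass of the sheets of $T_1$ closest to the point considered. By choosing sheets at random, we reduce the problem to an inequality for finitely many disjoint moving points, with a constant independent of their number. This inequality is an elementary, non-sharp relative of Yamanoi's second main theorem for moving targets [Ya], which suggested it but is not used.

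Section 2 contains definitions and preliminaries. The basic inequality is proved in Section 3, and the intersection formula in Section 4. Section 5 treats strongly approximable currents and birational maps.

## 2. Definitions and some examples

"Current" means positive closed $(1,1)$-current, $\|T\|$ is its trace measure, $\mathbf M$ denotes mass, and $dd^c=\frac i\pi\partial\bar\partial$. The product $dd^cu\wedge T=dd^c(uT)$ is *admissible* if $u\in L^1_{loc}(\|T\|)$. By Siu's theorem, a diffuse current has positive Lelong number at countably many points at most.

We use the following facts [De1, III.4 and III.7]. If a psh function $\varphi$ is locally bounded outside a discrete set, then $dd^c\varphi\wedge T$ is admissible and its atoms lie in this set. If $\psi\le\varphi+O(1)$ is another such function, the atoms of $dd^c\psi\wedge T$ are at least those of $dd^c\varphi\wedge T$. We call this the *comparison principle*.

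A *flow box* is a compact family of disjoint holomorphic graphs in local coordinates. A *weak lamination* is a countable union of flow boxes whose discs have no isolated intersection points [Du3]. Its discs assemble into disjoint, injectively immersed leaves. In a chart, let $k(x)$ be the norm of the second fundamental form of the leaf at $x$. Let $\varrho(x)$ be the supremum of the $r$ such that the leaf contains a graph of slope at most $1$ over the disc of radius $r$ about $x$ in its tangent line.

**Definition 2.1.** *A current $T$ is of finite type if it is locally carried by, and tangent to, a weak lamination such that:*

*i. if $\mathcal L$ is a Borel family of discs contained in leaves and closed in an open set $V$, then $\mathbf 1_{\mathcal L}T$ is closed in $V$;*

*ii. $\|T\|(\varrho<r)=O(r^2)$;*

*iii. $\int k^2\,d\|T\|<\infty$.*

These conditions do not depend on the chart, and uniformly laminar currents satisfy them. Suppose that $\mathcal L$ consists of graphs over a disc. By i, the part of $T$ carried by any Borel subfamily projects to a constant function on the disc. Therefore
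$$\mathbf 1_{\mathcal L}T=\int_{\mathcal L}[\Gamma]\,d\tau(\Gamma)\tag{1}$$
for a measure $\tau$, which has no atoms if $T$ is diffuse.

For diffuse $T_1,T_2$ of finite type, $T_1\dot\wedge T_2$ is the measure carried by the intersection of the two laminations which equals $\iint[\Gamma_1\cap\Gamma_2]\,d\tau_1d\tau_2$ on $\mathcal L_1\cap\mathcal L_2$, for all such families. Only isolated intersections are counted, and tangencies do not contribute [BLS, Lemma 6.4]. This measure has no atoms. It is an increasing limit of products of uniformly laminar currents on finer and finer subdivisions, as in [Du2]. The proof of Theorem 4.1 will show that, in the situations considered there, it does not depend on the chosen laminations.

We next recall some facts about $I_p$ (see [FJ]). It vanishes if and only if $\nu(T_1,p)\nu(T_2,p)=0$. Let $\pi$ be a finite sequence of blow-ups above $p$, and $\hat T$ the strict transform of a diffuse current $T$. The partial sum of $I_p(dd^c\varphi,T)$ over the centres of $\pi$ is
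$$I^\pi(\varphi,T)=\sum_E\operatorname{ord}_E(\varphi)\,(\hat T\cdot E),\qquad \hat T\cdot E\ge0,\tag{2}$$
where $E$ runs over the exceptional curves and $\operatorname{ord}_E\varphi$ is the generic Lelong number of $\varphi\circ\pi$ along $E$. If $\varphi$ has an isolated analytic singularity at $p$, Noether's formula says that $dd^c\varphi\wedge T$ has mass $I_p(dd^c\varphi,T)$ at $p$. For general psh functions, atoms are not determined by Lelong numbers [LX].

**Example 2.2.** Average the lines through $0\in\mathbb C^2$ against two diffuse probability measures with disjoint supports. The resulting currents are of finite type, with $T_1\dot\wedge T_2=0$ and $T_1\wedge T_2=[0]$. So the atomic term does occur.

**Example 2.3.** Demailly's current $dd^c\max(\log^+|z|,\log^+|w|)$ has flat leaves, and its self-intersection is diffuse and not geometric [Du2, Exemple 2.3]. It satisfies Definition 2.1 with $O(r)$ in place of $O(r^2)$. So $O(r)$ would not suffice.

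We now describe Kiselman's attenuation. Let $u$ be psh, and let $\Psi_v(x,s)$ be its mean on the circle $\{x+\zeta v:\ |\zeta|=e^s\}$. For $\theta>0$ put
$$u_v^\theta(x)=\inf_{s\le0}\big(\Psi_v(x,s)-\theta s\big),\qquad W^\theta=\int_{|v|=1}u_v^\theta\,dv,\qquad u_*^\theta(x)=\inf_{s\le0}\Big(\sup_{B(x,e^s)}u-\theta s\Big),$$
where $dv$ is the invariant probability measure on the sphere. By Kiselman's minimum principle, $u_v^\theta(x)$ is psh in $(x,v)$. All three functions decrease to $u$ as $\theta\to0$.

Replacing $s\le0$ by $s\le s_0<0$ changes these functions by at most $\theta|s_0|$. So we may dilate and assume that $u$ is defined well beyond the balls involved. Write $\omega(\theta)=\theta(1+|\log\theta|)$.

**Lemma 2.4.** *Locally uniformly in the points $x$ where $\nu(dd^cu,x)=0$,*
$$\int|u_v^\theta-W^\theta|\,dv\le C\theta\qquad\text{and}\qquad 0\le u_*^\theta-W^\theta\le C\omega(\theta).$$

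**Proof:** Fix $x$. The psh function $f(v)=u_v^\theta(x)$ is finite for almost every $v$, and $f(2v)\le f(v)+\theta\log2$. Let $A_R$ and $M_R$ be its mean and its maximum on $|v|=R$. The Poisson inequality gives $M_1-M_2\le c(A_2-M_2)$ with $c>0$. Since $M_2\le M_1+\theta\log 2$ and $A_2\le A_1+\theta\log2$, we get $M_1\le A_1+C\theta$. Thus $u_v^\theta\le W^\theta+C\theta$ for all unit $v$, which implies the first estimate.

Clearly $W^\theta\le u^\theta_*$. The function $\theta\mapsto W^\theta(x)$ is concave and nondecreasing, so there is $s_0\le0$ with $W^{\theta'}+\theta's_0\le W^\theta+\theta s_0$ for all $\theta'>0$. By Legendre duality,
$$\Psi_v(x,s_0-C)=\sup_{\theta'>0}\big(u_v^{\theta'}+\theta'(s_0-C)\big)\le W^\theta+\theta s_0.$$
The same bound then holds for the mean of $u$ on the sphere of radius $R=e^{s_0-C}$. The maximum of $u$ on this sphere exceeds its mean by a locally bounded amount. The Poisson inequality therefore gives $u\le W^\theta+\theta s_0+C'\theta$ on $B(x,\min(\theta,\frac12)R)$, and the second estimate follows. $\square$

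**Lemma 2.5.** *If $T_1=dd^cu$ and $T_2$ are diffuse, then $W^\theta$ is locally bounded outside a discrete set, and $(dd^cW^\theta\wedge T_2)(\{p\})\to I_p(T_1,T_2)$ as $\theta\to0$.*

**Proof:** Demailly's approximants $\varphi_m$ of a psh function $\varphi$ have analytic singularities and satisfy $\varphi-C\le\varphi_m\le\sup_{B(x,r)}\varphi+\frac1m\log(C/r^2)$ [De2, Proposition 3.1]. Hence $\varphi_m\le\varphi_*^{2/m}+C$. Their singularities are isolated if $dd^c\varphi$ is diffuse.

By Lemma 2.4, $u-C\le u_m\le W^\theta+C'$ for $m\ge2/\theta$. This proves the first assertion. By the comparison principle and (2), the atom is at most $I_p(dd^cu_m,T_2)\le I_p(T_1,T_2)$.

For the converse, fix $\pi$ and $E$. For some $N$, if $x$ lifts to a point at small distance $d$ from a generic point of $E$, then $B(x,d^N)$ lifts to points at distance $O(d)$ from $E$. Consequently every psh function $\psi\le\varphi_*^\theta+O(1)$ satisfies $\operatorname{ord}_E\psi\ge\operatorname{ord}_E\varphi-N\theta$.

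Apply this first to the approximants of $\varphi=W^\theta$. With the comparison principle and Noether's formula, it shows that the atom is at least $I^\pi(W^\theta,T_2)$. Applied to $\psi=W^\theta$ and $\varphi=u$, it shows that $I^\pi(W^\theta,T_2)\to I^\pi(u,T_2)$. $\square$

## 3. Uniformly laminar currents

The mechanism of the proof is visible in a flow box $T=\int[w=f_a(z)]\,d\tau(a)$. On the leaf $w=f_0(z)$, the potential is formally $\int\log|g_a|\,d\tau(a)$ with $g_a=f_a-f_0$. Attenuation removes the mass $\theta$ of indices for which $|g_a|$ is smallest. The quotients $g_a/g_b$ omit $0$ and $1$, so by Schottky's theorem the ordering of the $|g_a|$ hardly depends on $z$. The attenuated potential is therefore harmonic on the leaf up to $O(\theta)$.

We need a version of this remark which allows monodromy and boundary. Let $S$ be a connected hyperbolic Riemann surface with a local biholomorphism $z:S\to\mathbb C$. Let $\delta(y)$ be the radius of the largest disc about $z(y)$ which lifts to $S$ through $y$. Derivatives are taken with respect to $z$.

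**Lemma 3.1.** *Let $g_1,\dots,g_n$ be holomorphic functions on $S$ which at every point are nonzero and pairwise distinct, and let $t=\min_a\log|g_a|$. There is a canonically defined locally Lipschitz function $H$ such that*
$$0\le-\Delta t\le\Delta H\qquad\text{and}\qquad|\nabla H|\le C/\delta,$$
*where $C$ is an absolute constant, independent of $n$ in particular.*

**Proof:** Let $\lambda|dz|$ be the Poincaré metric, so that $\Delta\log\lambda=\lambda^2$ and $\lambda\le2/\delta$. We have $\lambda=2|f'|/(1-|f|^2)$, where $f$ is a branch of the inverse of the universal covering with $f(y)=0$. This branch is univalent on the disc of radius $\delta(y)$. Bieberbach's inequality gives $|\nabla\log\lambda|(y)=|f''/f'|(y)\le4/\delta(y)$.

On the universal cover, convolve $t$ with a fixed smooth radial probability kernel supported in the hyperbolic unit ball. The result $\tilde t$ descends to $S$.

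Let $a$ realize the minimum at $y$. Each $g_a/g_b$ with $b\ne a$ omits $0$ and $1$ and has modulus at most $1$ at $y$. By Schottky's theorem, $-C\le t-\log|g_a|\le0$ on the ball of radius $3$ about $y$. Convolution preserves the harmonic function $\log|g_a|$, so at $y$ we get
$$|\Delta\tilde t|\le C_1\lambda^2,\qquad|\nabla\tilde t-\nabla\log|g_a||\le C_1\lambda.$$
For almost every $y$ we also have $\nabla t=\nabla\log|g_a|$. The function $H=\tilde t-t+C_1\log\lambda$ has the required properties. $\square$

## 4. Currents of finite type

**Theorem 4.1.** *Assertions i and ii of the theorem in the introduction hold for all diffuse currents of finite type.*

Since $T\dot\wedge T=0$, and since diffuse uniformly laminar currents have zero Lelong numbers, we obtain:

**Corollary 4.2.** *A diffuse current of finite type on a projective surface satisfies $\{T\}^2=\sum_pI_p(T,T)$. If it is uniformly laminar, then $\{T\}^2=0$. In particular $\mathbb P^2$ carries no nonzero diffuse uniformly laminar closed current.*

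The remainder of the section proves Theorem 4.1. We work in a ball $U$ where Definition 2.1 applies, and all estimates are on compact subsets of $U$.

Given a unit vector $v$, take unitary coordinates $(z,w)$ with $v=\partial/\partial w$. For a current $T$ of finite type, put $\sigma=\frac1{2\pi}dA(z)\wedge T$, where $dA$ is the area form, and let $\mu_z$ be the slices of $T$ by vertical lines. The symbols $\nabla$, $\Delta$ and $w'$ denote derivatives along the leaves with respect to $z$.

Let $\delta(x)$ be the radius of the largest disc about $z(x)$ over which the leaf through $x$ continues as a graph in $U$. If $\zeta$ is an obstruction on the boundary of this disc, then $\delta\le|z-\zeta|$ near $x$, with equality at $x$. So along the leaves $\log\delta$ is superharmonic, $\delta$ is $1$-Lipschitz, and $|\nabla\delta|=1$ almost everywhere.

Over a disc of radius $r/10$, the points with $\delta\ge r$ lie on graphs over the doubled disc, and (1) applies to these graphs. Using a partition of unity in $z$, we may thus *integrate by parts along the leaves against any leafwise Lipschitz function which vanishes where $\delta<r$ and outside a compact set*. The same holds on fibre products over $z$, with the product measures. The functions we use, including $H$, are defined through suprema over Borel families of discs or through uniformization, and are universally measurable.

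**Lemma 4.3.** *For almost every $v$:*

*a. the points with vertical tangent are $\|T\|$-negligible, and $\int|w'|^3d\sigma<\infty$;*

*b. $\sigma(\delta<r)\le Cr^2$ for all $r>0$.*

**Proof:** Let $\alpha(x)$ be the norm of $dz$ on the tangent line at $x$. For random $v$, $\alpha^2$ is uniformly distributed in $[0,1]$. Since $2\pi\sigma=\alpha^2\|T\|$ and $|w'|\le1/\alpha$, Fubini's theorem gives a.

Write the leaf as a graph $f$ over its tangent line. Then $|f'(\zeta)|\le k|\zeta|+C|\zeta|^2/\varrho^2$. So the derivative of $z$ varies by less than $\alpha/2$ for $|\zeta|\le c\min(\alpha/k,\sqrt\alpha\,\varrho)$, and
$$\delta\ge c\min(\alpha^2/k,\ \alpha^{3/2}\varrho).$$
The average over $v$ of $\alpha^2\mathbf 1_{\delta<r}$ is therefore at most $C\big(k^2r^2+\min(1,(r/\varrho)^{8/3})\big)$. By Definition 2.1, the average of $\sigma(\delta<r)$ is $O(r^2)$.

Fix a cutoff function $\phi$ and put $A(r)=\int\phi\,\delta^{-2}\mathbf 1_{r<\delta<2r}\,d\sigma$. For almost every $v$ we have $\delta^{-1}\in L^{3/2}(\sigma)$ and, by Fatou's lemma, $\liminf_{r\to0}A(r)<\infty$.

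Test $\Delta\log\delta\le0$ against $\phi$ times a trapezoidal function of $\log\delta$, rising for $r'<\delta<2r'$ and falling for $r<\delta<2r$. This gives
$$A(r)\le A(r')+\int|\nabla\phi|\,\delta^{-1}d\sigma.$$
The last integral is finite by a and Hölder's inequality. So $A$ is bounded, and b follows. $\square$

Call such a direction *good*. For a good direction, let $\kappa$ be a weak limit of $r^{-2}\mathbf 1_{\delta<4r}\,\sigma$ along a sequence $r\to0$.

**Lemma 4.4.** *Let $T=dd^cu$ be diffuse and $v$ good. The convolutions of $u$ in the variable $w$ with smooth kernels are continuous, and $\mu_z$ depends continuously on $z$. For every $\theta>0$, the set where $\mu_z(\{w\})\ge\theta$ is discrete, and $u_v^\theta$ is locally bounded outside it.*

**Proof:** Let $\eta(w)$ be a test function. The function $U_\eta(z)=\int u\,\eta\,dA(w)$ is a difference of subharmonic functions, and $\Delta U_\eta$ is a multiple of $\int\eta|w'|^2d\mu_z$. The slice masses are themselves of the form $U_{\Delta\eta}$, so they lie in every $L^s$. By Lemma 4.3a and Hölder's inequality, $\Delta U_\eta\in L^p$ for some $p>1$. So $U_\eta$ is continuous, which gives the first two assertions. In particular the slices have locally bounded mass.

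Suppose that $\mu_{z_0}(\{w_0\})=\theta$. Over $D(z_0,2r)$, remove from $T$ the part carried by graphs over this disc. The remainder $R$ is closed. Its slice at $z_0$ still has the atom $\theta$, and over $D(z_0,r)$ it is carried by $\{\delta<4r\}$.

Take $\eta\ge0$ with $\eta(w_0)=1$. The gradient of $z\mapsto\int\eta\,dR_z$ is bounded by $C\int|w'|d\mu_z$, which is in $L^3$. By Morrey's inequality this function is at least $\theta-O(r^{1/3})$ on $D(z_0,r)$. Hence $\kappa(\{(z_0,w_0)\})\ge\theta/2$, which proves discreteness.

Finally, $\partial_s\Psi_v(x,s)=\mu_z(\overline D(w,e^s))$. Near a point where the atom is less than $\theta$, this is less than $\theta$ for all $s\le s_0$, for some $s_0$. Then $u_v^\theta\ge\Psi_v(\cdot,s_0)$, which is bounded below by a continuous convolution. $\square$

Now let $T_1=dd^cu$ and $T_2$ be diffuse of finite type, and put $G=T_1\dot\wedge T_2$. Fix $v$ which is good for both currents and such that $G$ does not charge the points where a leaf is vertical. This holds for almost every $v$. We drop $v$ from the notation and use indices $1,2$ for $\sigma,\mu_z,\delta,\kappa$, taking both $\kappa_i$ along the same sequence.

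We consider pairs $(x,a)$ on the same vertical line, with $x$ on a leaf of $T_2$ and $a$ on a leaf of $T_1$. The symbol $\iint$ refers to the measure $d\mu^1_z(a)\,d\sigma_2(x)=d\mu^2_z(x)\,d\sigma_1(a)$. The function $g_a=w(a)-w(x)$ is holomorphic along the two leaves, and $g_a'\in L^3$. Let $\delta(x,a)$ be the radius of the largest disc about $z$ over which the two leaves continue as disjoint graphs. Put $m(x,s)=\mu_z^1(\overline D(w,e^s))$.

Fix $\chi=\chi_0^3$, where $\chi_0$ is smooth and increases from $0$ to $1$ on $[1,2]$. Fix also a smooth function $h_0$ increasing from $0$ to $1$ on $[-1,0]$. Put
$$h_-(s)=h_0(s+M),\qquad u_M=\int h_-'(s)\Psi(\cdot,s)\,ds,\qquad\Phi_M=dd^cu_M\wedge T_2.$$
We claim that
$$\Phi_M=\Big(\int h_-'(\log|g_a|)\,|g_a'/g_a|^2\,d\mu_z^1(a)\Big)\sigma_2.\tag{3}$$
Indeed, on a graph $w=f(z)$, change the coordinate $w$ to $w-f(z)$. This shows that $\Delta u_M$ is the function in brackets. The function $u_M$ is bounded and subharmonic along the leaves, and $\nabla\chi(\delta_2/r)$ is bounded in $L^2(\sigma_2)$. Caccioppoli's inequality then gives $\nabla u_M\in L^2(\sigma_2)$. Now integrate by parts against $\chi(\delta_2/r)$ times a test function. The terms containing $\nabla\chi(\delta_2/r)$ tend to $0$, because its support has measure $O(r^2)$. This proves (3).

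We make the following assumption, which will be checked in both cases of the theorem:

**(B)** *The measures $\Phi_M$ are locally uniformly bounded as $M\to\infty$.*

By (3) and Fatou's lemma, their cluster values dominate $G$. So $G$ is locally finite. The objects we study are the measures
$$\Theta_q=\int_0^\infty qe^{-q\theta}\;dd^cu^\theta\wedge T_2\;d\theta,\qquad q\ge1.$$

**Proposition 4.5.** *Assume (B). As $q\to\infty$, the measures $\Theta_q$ are locally bounded, and every cluster value of their non-atomic parts is at most $C_0G$, where $C_0$ is an absolute constant.*

**Proof:** Fix a test function $0\le\phi\le1$ and $\varepsilon>0$. By Lemma 4.4, the slices have only countably many atoms altogether. So we can choose a finite set $F\subset\mathbb C$, and then $\rho>0$, such that near $\operatorname{Supp}\phi$
$$\int_{z\notin F}\mu_z^2(\overline D(w,5\rho))\,d\kappa_1+\int_{z\notin F}\mu_z^1(\overline D(w,5\rho))\,d\kappa_2<\varepsilon.\tag{4}$$

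*Step 1: random sheets.* Take $M>1-\log\rho$, and put $h_+(s)=h_0(s-\log\rho)$ and $h=h_--h_+$. Define
$$V_M^\theta=u_M+\int h(s)\min(m(\cdot,s),\theta)\,ds.$$
This is the average of the psh functions $\min_{s_-\le s\le s_+}\big(\Psi(\cdot,s)+\theta(s_+-s)\big)$, where $s_\pm$ have densities $h'_\pm$. As $M\to\infty$, it decreases to a psh function $V^\theta$ with $|V^\theta-u^\theta|\le C_\rho\theta$.

Given $x=(z,w)$, let $A$ be a Poisson process of intensity $q\mu_z^1$. Put $t=\min_{a\in A}\log|g_a|$ and $\beta(t)=-\int_t^\infty h$. The probability that $t\le s$ is $1-e^{-qm(x,s)}$. Hence
$$Y:=\int_0^\infty qe^{-q\theta}V_M^\theta\,d\theta=u_M-\frac1q\,\mathbf E\,\beta(t).$$
Define
$$\Lambda_{q,M}=\Phi_M-\frac1q\,\mathbf E\big[h_-'(t)|\nabla t|^2\big]\sigma_2,\qquad N_{q,M}=dd^cY\wedge T_2-\Lambda_{q,M}.$$
Apply Mecke's formula [LP] to the nearest point of $A$. Together with (3), it gives
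$$0\le\Lambda_{q,M}\le\big(1-e^{-qm(\cdot,-M)}\big)\Phi_M.$$
The function $m$ is upper semicontinuous. So by (B), as $M\to\infty$ the cluster values of $\Lambda_{q,M}$ are carried by the countable set of atoms of the slices, and their mass is bounded independently of $q$. We shall prove that
$$N_{q,M}\ge0\qquad\text{and}\qquad\limsup_{q\to\infty}\ \sup_M\int\phi\,dN_{q,M}\le C_0\Big(\int\phi\,dG+\varepsilon\Big).\tag{5}$$

This implies the proposition. Indeed, let $\Theta'_q$ be defined like $\Theta_q$, with $V^\theta$ in place of $u^\theta$. By Fatou's lemma, $\phi\Theta'_q$ is dominated by a limit of $\phi\Lambda_{q,M}+\phi N_{q,M}$ as $M\to\infty$. Its non-atomic part is thus dominated by the limit of $\phi N_{q,M}$. Finally $\Theta_q-\Theta'_q\to0$ weakly, and the two measures have the same atoms by the comparison principle.

*Step 2: cutoffs.* Let $r_0\ll\rho$, to be chosen in Step 4. Write $\phi=\sum\phi_j$ with $\phi_j\ge0$ supported in $D(z_j,r_0)\times D(w_j,\rho)$.

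Define a function $\eta_j$ on the leaves of $T_1$ over $D(z_j,2r_0)$ as follows. It equals $1$ on the graphs over this disc which stay in $D(w_j,4\rho)$. Elsewhere it equals $\chi(4-|w-w_j|/\rho)$. When $x\in\operatorname{Supp}\phi_j$, we have:

- $\eta_j(a)=1$ if $|g_a|\le\rho$, and $\eta_j(a)=0$ if $|g_a|>5\rho$;
- $\nabla\eta_j(a)=0$ if $\delta_1(a)>Cr_0/\rho$, by the Schwarz lemma.

For small $r,r_1>0$ put
$$\chi_a=\chi(\delta(x,a)/r),\qquad\zeta=\chi(\delta_2(x)/r)\,\chi(\operatorname{dist}(z,F)/r_1).$$
On $\operatorname{Supp}\phi_j$ we now give $A$ the intensity $q\,\eta_j(a)\chi_a\,d\mu_z^1(a)$. Its law has density
$$P=\exp\Big(-q\int\eta_j\chi_a\,d\mu_z^1\Big)\prod_{a\in A}\eta_j(a)\chi_a$$
with respect to $\sum_n\frac{q^n}{n!}(\mu_z^1)^{\otimes n}$.

We regard $(x,A)$ as a point of the fibre product of $n+1$ leaves, and $\phi_j\zeta P$ as a test function on it. This function is Lipschitz along the leaves. It vanishes unless
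$$\delta_A:=\min\big(\delta_2(x),\min_{a\in A}\delta(x,a)\big)\ge r,$$
so integration by parts is allowed. We have $\nabla P=(S+S')P$, where
$$S=\sum_{a\in A}\frac{\nabla\eta_j}{\eta_j}(a)-q\int\chi_a\nabla\eta_j\,d\mu_z^1,\qquad S'=\sum_{a\in A}\frac{\nabla\chi_a}{\chi_a}-q\int\eta_j\nabla\chi_a\,d\mu_z^1.$$
Write $\langle f\rangle=\sum_j\int\phi_j\zeta\,\mathbf E[f]\,d\sigma_2$. When $f$ is a leafwise measure, such as $\Delta t$, this is computed in flow boxes using (1). The $L^p$ norms below refer to $\sigma_2$ and the law of $A$.

Suppose that $\delta(x,a)<2r$. Then $\delta_1(a)<4r$, or $\delta_2(x)<4r$, or the pair lies in the disc of radius $2r$ of the fibre product centred at an intersection point of the two leaves. By Lemma 4.3b, the boundedness of the slices and the finiteness of $G$, we get
$$\iint\mathbf 1_{\delta(x,a)<s}\le Cs^2\qquad\text{for all } s>0.\tag{6}$$
Use (4) in the first two cases and dominated convergence in the third. As $r\to0$ along the sequence defining the $\kappa_i$, we get, with an absolute constant,
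$$\limsup_{r\to0}\ r^{-2}\iint_{|g_a|\le5\rho}\phi\,\zeta\,\mathbf 1_{\delta(x,a)<2r}\le C\Big(\int\phi\,dG+\varepsilon\Big).\tag{7}$$
By (6), the event $\delta_A<s$ has measure at most $Cqs^2$. Consequently, for Borel sets $B$,
$$\|1/\delta_A\|_{3/2}\le C\sqrt q,\qquad\int_B\mathbf E[1/\delta_A]\,d\sigma_2\le C\sqrt{q\,\sigma_2(B)}.\tag{8}$$

*Step 3: an expression for $N_{q,M}$.* Along the leaves of the fibre product,
$$\Delta\beta(t)=(h_-'-h_+')(t)\,|\nabla t|^2+h(t)\,\Delta t.$$
Writing $\beta$ for $\beta(t)$, Green's formula gives
$$\int\zeta P\,(\phi_j\Delta\beta-\beta\Delta\phi_j)=-\int\nabla(\zeta P)\cdot(\phi_j\nabla\beta-\beta\nabla\phi_j).$$

The term containing $S$ vanishes. Indeed $S$ has mean zero and depends only on the points with $|g_a|>\rho$, whereas $\beta$ and $\nabla\beta$ depend only on the other points.

For fixed $q$ and $M$, the vector $\phi_j\nabla\beta-\beta\nabla\phi_j$ is bounded in $L^3$. By Lemma 4.3b and (6), $\|\nabla\zeta\|_{3/2}+\|S'\|_{3/2}=O(r^{1/3}+r_1^{1/3})$. So the right-hand side tends to $0$ as $r\to0$ and then $r_1\to0$.

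Summing over $j$ and using the definition of $N_{q,M}$, we obtain
$$q\int\phi\,dN_{q,M}=\lim_{r_1\to0}\lim_{r\to0}\big\langle h_+'(t)|\nabla t|^2-h(t)\Delta t\big\rangle.\tag{9}$$
This computation is valid for every test function. Since $\Delta t\le0$, it shows that $N_{q,M}\ge0$.

The first term in (9) is at most $C_\rho\int\mathbf E\max_a|g_a'|^2d\sigma_2$. This is $O(q^{2/3})$, since $g_a'\in L^3$. The second is at most $\langle-\Delta t\rangle$, which does not depend on $M$.

*Step 4: the estimate of $\langle-\Delta t\rangle$.* Almost surely the points of $A$ are distinct from each other and from $x$, because the currents are diffuse. The points of $A$ remain distinct under continuation, because $T_1$ is laminar.

So Lemma 3.1 applies to the leaf of $(x,A)$ in the fibre product, once the zeros of the $g_a$ are removed. On this surface the function $\delta$ of the lemma is $\delta_A$. (Take $H=0$ if $A$ is empty.) Integrating by parts,
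$$\langle-\Delta t\rangle\le\langle\Delta H\rangle\le C\sum_j\int\mathbf E\Big[\frac{|\nabla\phi_j|+\phi_j|\nabla\zeta|+\phi_j\zeta|S'|+\phi_j|S|}{\delta_A}\Big]d\sigma_2,$$
where we may restrict to $\delta_A\ge r$. We bound the four terms.

- Since $\nabla\phi_j\in L^3$, the first term is $O(\sqrt q)$ by (8).
- In the second term, the cutoff $\chi(\delta_2/r)$ contributes $O(1)$ by Lemma 4.3b. The cutoff near $F$ has gradient $O(1/r_1)$ on a set of measure $O(r_1^2)$, so it contributes $O(\sqrt q)$ by (8). Both bounds are uniform in $r$ and $r_1$.
- We have $\mathbf E|S'|\le Cqr^{-1}\int\eta_j\mathbf 1_{\delta(x,a)<2r}\,d\mu_z^1$ and $\delta_A\ge r$. By (7), the third term is in the limit at most $Cq(\int\phi\,dG+\varepsilon)$, with $C$ absolute.
- For a compensated Poisson sum $S$ of a function $f$ with intensity $\iota$, Rosenthal's inequality reads $\mathbf E|S|^3\le C(\int|f|^2d\iota)^{3/2}+C\int|f|^3d\iota$. Since the slices are bounded, it gives
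$$\sum_j\int\phi_j\,\mathbf E|S|^3d\sigma_2\le Cq^{3/2}\rho^{-3}\int_{\delta_1\le Cr_0/\rho}|w'|^3d\sigma_1.$$
The last integral tends to $0$ with $r_0$. The first bound in (8) holds for the measure $\sum\phi_j\sigma_2$ with a constant independent of $r_0$. By Hölder's inequality, we can fix $r_0$, independently of $q$, so that the fourth term is at most $\varepsilon q$.

Together with (9), these bounds prove (5). $\square$

The constant $C_0$ can now be replaced by an equality. By the comparison principle, $(dd^cu^\theta\wedge T_2)(\{p\})$ increases to a limit $\alpha_v(p)$ as $\theta\to0$.

**Proposition 4.6.** *Under (B), $\Theta_q\to G+\sum_p\alpha_v(p)[p]$.*

**Proof:** The atomic part of $\Theta_q$ increases to $\sum\alpha_v(p)[p]$. Let $\Theta$ be a cluster value of the non-atomic parts, so that $\Theta\le C_0G$.

The measure $G$ is carried by countably many sets $\mathcal L_1\cap\mathcal L_2$, where the $\mathcal L_i$ are flow boxes in a small ball whose discs meet only at isolated points. It suffices to prove that $\Theta=G$ on such a set. In the ball, write $T_i=S_i+R_i$ with $S_i=\mathbf 1_{\mathcal L_i}T_i$. The product $S_1\wedge S_2$ is admissible and geometric [Du2, Proposition 3.3 and Théorème 3.1].

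Write $u=u'+u''$, where $dd^cu'=S_1$. We have $u^\theta=\Psi(\cdot,0)-\int_{-\infty}^0(m-\theta)^+ds$, and $m\mapsto(m-\theta)^+$ is superadditive. Therefore
$$u'+(u'')^\theta\le u^\theta\le(u')^\theta+(u'')^\theta.$$
As $(u')^\theta\to u'$ in $L^1(\|S_2\|)$, it follows that
$$\Theta_q(T_1,T_2)-\Theta_q(T_1,R_2)-\Theta_q(R_1,S_2)\longrightarrow S_1\wedge S_2.$$

Proposition 4.5 applies to the pairs $(T_1,R_2)$ and $(R_1,S_2)$. Indeed (B) is inherited through (3). The direction remains good because, by the Schwarz lemma, shrinking the ball divides $\delta$ by a bounded factor on compact sets. Taking non-atomic parts in the limit, we get
$$0\le\Theta-S_1\wedge S_2\le C_0\,(T_1\dot\wedge R_2+R_1\dot\wedge S_2).$$
On $\mathcal L_1\cap\mathcal L_2$ the right-hand side vanishes, and $S_1\wedge S_2=G$. $\square$

**Proof of Theorem 4.1:** We first check (B). In case i it holds because $u_M$ decreases to $u\in L^1_{loc}(\|T_2\|)$.

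In case ii, take charts given by a finite morphism $\pi:X\to\mathbb P^2$ which is étale at the point considered. In such a chart $T_i\le\pi_*T_i$. Any mollification of $\pi_*T_1$ by translations of $\mathbb C^2$ has intersection at most $\deg\pi_*T_1\cdot\deg\pi_*T_2$ with $\pi_*T_2$. Mollifying $u_M$ and passing to the limit, we get the same bound for the mass of $\Phi_M$.

Let $\overline\Theta_q$ be defined like $\Theta_q$, with $W^\theta$ in place of $u_v^\theta$. By Lemma 2.4, the average over $v$ of $|\int\phi\,d\Theta_q-\int\phi\,d\overline\Theta_q|$ is $O(1/q)$. So along $q=2^n$ the two sequences have the same limit for almost every $v$. In particular $\alpha_v$ is almost surely independent of $v$.

By monotone convergence and Lemma 2.5, $\int\alpha_v(p)\,dv=I_p(T_1,T_2)$. Thus, along $q=2^n$,
$$\overline\Theta_q\longrightarrow G+\sum_pI_p(T_1,T_2)[p].\tag{10}$$
In case i, $W^\theta$ decreases to $u$, so the limit is $T_1\wedge T_2$. This proves i.

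In case ii, write $T_1=\gamma+dd^c\varphi$ with $\gamma$ smooth. Cover $X$ by finitely many charts as above, with a partition of unity $(\chi_j)$. In the $j$-th chart, $T_1$ has a potential $u_j=\varphi+f_j$ with $f_j$ smooth. Let $W_j^\theta$ be the corresponding attenuation.

Restricting to $s\le\log\theta$ in the definition of $(u_j)_*^\theta$ changes it by $O(\omega(\theta))$. Moreover the balls of two charts are comparable. By Lemma 2.4, the functions $W_j^\theta-f_j$ therefore agree on overlaps up to $O(\omega(\theta))$. So the limit in (10) does not depend on the chart. Since $\sum dd^c\chi_j=0$,
$$\sum_j\int\chi_j\,dd^cW_j^\theta\wedge T_2=\int\gamma\wedge T_2+\sum_j\int(W_j^\theta-f_j)\,dd^c\chi_j\wedge T_2=\{T_1\}\cdot\{T_2\}+O(\omega(\theta)).$$
Integrate against $qe^{-q\theta}d\theta$ and apply (10) to obtain ii. $\square$

## 5. Strongly approximable currents

Let $C$ be a reduced curve, possibly with boundary, and $z$ a meromorphic function. For $x\in C$, let $\delta(x)$ be the radius of the largest disc about $z(x)$ over which $C$ continues as a graph made of smooth points. The *$z$-area* is the measure $z^*dA$.

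**Definition 5.1.** *A current $T$ is strongly approximable if each point has a neighbourhood $U$ with the following property. There are reduced curves $C_n$, possibly with boundary and extending outside $U$, such that $d_n^{-1}[C_n]\to T$ in $U$. There are also two meromorphic functions $z,w$, which are coordinates on $U$, such that:*

*i. the area of $C_n$ for the spherical metrics pulled back by $z$ and $w$ is $O(d_n)$;*

*ii. for each $r$ and all large $n$, the part of $C_n$ above $z(U)$ where $\delta<r$ has $z$-area at most $Cr^2d_n$, and likewise for $w$.*

This covers Définition 4.1 of [Du2]. There $z,w$ are two linear projections, $C_n$ has area $d_n$, and the components of $C_n$ which are not graphs over the squares of a grid of mesh $r$ have total $z$-area $O(r^2d_n)$. Four translated grids of mesh $4r$ give ii. The projections may be different for $T_1$ and $T_2$.

The definition also covers the limits considered in [Du1, Du4] on a projective surface. For these, the geometric genus of $C_n$ and the total number of its branches at singular points are $O(d_n)$. By the Riemann–Hurwitz formula, the local degrees of $z$ at its critical points and at these branches add up to $O(d_n)$, and this gives ii.

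**Proposition 5.2.** *Strongly approximable currents are of finite type.*

With Theorem 4.1, this proves the theorem of the introduction. Before giving the proof, we deduce the dynamical consequence.

**Corollary 5.3.** *Let $f$ be a birational map of a rational surface with dynamical degree $\lambda_1>1$. On an algebraically stable model, its Green currents satisfy*
$$\mathbf M(T^+\dot\wedge T^-)=\{T^+\}\cdot\{T^-\}>0.$$
*Consequently $f$ has a mixing invariant probability measure of entropy $\log\lambda_1$, and this is the maximal entropy.*

**Proof:** We use the following facts from [DF, Du1], collected in [Du4, §2]. An algebraically stable model exists. On it, $T^\pm$ are diffuse limits of curves as above, and $\{T^+\}\cdot\{T^-\}>0$. The Lelong numbers of $T^\pm$ vanish outside the indeterminacy sets of the iterates $f^{\pm n}$, $n\ge 1$.

By algebraic stability, the sets for $T^+$ and for $T^-$ are disjoint. So all the $I_p(T^+,T^-)$ vanish, and Theorem 4.1 gives the formula.

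Theorem 1 of [Du4] states that if $T^+$ and $T^-$ have nontrivial geometric intersection, then this intersection is an invariant mixing measure, of entropy $\log\lambda_1$ once normalized. It does not charge curves, so it passes to every birational model. Its entropy is maximal by [DS]. $\square$

**Proof of Proposition 5.2:** We shrink $U$ when needed. The main point is a bound on total curvature. As in [Di], we obtain it by lifting the curves to the projectivized tangent bundle, here that of $\mathbb C\times\mathbb P^1$.

On the part of $C_n$ where $\delta>0$, put
$$F=\log\big(1+|w'|^2(1+|w|^2)^{-2}\big)\ge0.$$
For a suitable Kähler metric, the area form of the lift is $\hat\omega=dd^cF+Ce^FdA(z)$. By i, $\int e^FdA=O(d_n)$. By ii and the concavity of the logarithm, for $s\le1/2$ and $n$ large,
$$\int_{\delta<s}F\,dA\le Cd_n\,s^2\log(1/s).\tag{11}$$

Replace $\delta$ by $\min(\delta,1)$. Let $\psi$ be a smooth convex increasing function of $\log\delta$ which vanishes for $\delta\le r^2$ and has slope $1$ for $\delta\ge2r^2$. Since $\log\delta$ is superharmonic, we can arrange that $\Delta\psi\le Cr^{-4}\mathbf 1_{\delta<2r^2}$. For a cutoff function $\phi(z)$, and $n$ large, (11) gives
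$$\int\phi\psi\,\Delta F=\int F\,\Delta(\phi\psi)\le\frac C{r^4}\int_{\delta<2r^2}F+C\int_{\delta>r^2}\frac F\delta+C\log\frac1r\int F\le Cd_n\log\frac1r.$$
Now $\hat\omega\ge0$, and $\psi\ge c\log(1/r)$ where $\delta\ge r$. Hence, with $C$ independent of $r$,
$$\int_{\delta\ge r}\phi\,\hat\omega\le Cd_n\qquad\text{for all large } n.\tag{12}$$
In $U$, the form $\hat\omega$ dominates a multiple of $k^2$ times the area form.

Cover the base by discs of radius $r$ with bounded overlap, and consider the graphs over the quadrupled discs on which $\delta\ge r$. By (12), only $O(d_n)$ of them have a lift of area greater than a small constant $\varepsilon_0$. These have total $z$-area $O(r^2d_n)$. For the others, the length–area inequality shows that the lift has small diameter over the tripled disc.

Call a point of $C_n\cap U$ *$r$-regular* if it is the centre of a graph of slope at most $2$ over a disc of radius $r$, for $z$ or for $w$, on which the corresponding $\delta$ is at least $r$. Use $z$ at the points where $|w'|\le1$, and $w$ at the others. The preceding discussion shows that, for large $n$, the points which are not $r$-regular have area $O(r^2d_n)$. The union of the graphs just described has total curvature $O(d_n)$.

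We pass to the limit as in [Du2, Proposition 4.4]. For each dyadic $r$, cover $U$ by balls $B$ of radius $cr$ with bounded overlap, where $c$ is a small constant. Keep the components of $C_n\cap B$ which contain an $r$-regular point. They are traces of $O(d_n)$ graphs of bounded slope over discs of radius $r/2$. Montel's theorem and a diagonal extraction give currents $T_B\le T$ in the balls $B$, which are integrals of such graphs and satisfy, at each scale,
$$\sum_B\|T-T_B\|(B)\le Cr^2,\qquad\sum_B\int_Bk^2\,d\|T_B\|\le C.$$
The approximating graphs consist of smooth points of $C_n$. By Hurwitz's theorem, the limit graphs, for all $B$ and all $r$, have no isolated intersections. They form a weak lamination carrying $T$, and the two estimates give conditions ii and iii of Definition 2.1.

Condition i follows by the analytic continuation argument of [Du3]. Let $\mathcal L$ and $V$ be as in that condition. A disc of $\mathcal L$ meets a disc of $T_B$ in a set which is open and closed in the part of the latter lying in $V$. So $\mathbf 1_{\mathcal L}T_B$ is closed in $B\cap V$. Let $(\chi_B)$ be a partition of unity with gradients $O(1/r)$. For a test $1$-form $\gamma$ in $V$,
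$$\langle\mathbf 1_{\mathcal L}T,d\gamma\rangle=\sum_B\langle\mathbf 1_{\mathcal L}(T-T_B),d(\chi_B\gamma)\rangle=O(r).$$
Letting $r\to0$ shows that $\mathbf 1_{\mathcal L}T$ is closed. $\square$

**Remark 5.4.** In [Du5] the term "strongly approximable" refers to a mass estimate on cubes alone, and woven currents are allowed. Our proof uses the curvature bound of Definition 2.1, which we derived from the original definition of [Du2]. Through Lemma 3.1 it also uses the disjointness of the leaves. We make no claim about woven currents.

**Remark 5.5.** We do not prove that the logarithm of the distance to the indeterminacy and critical sets is integrable for the measure of Corollary 5.3. When it is, [LZ] shows that this is the only measure of maximal entropy with that property, and that the saddle periodic points equidistribute towards it.
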